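# Sparse Fourier Transform Below $k\log^2 n$

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the time needed to approximate the Fourier transform of a general $n$-dimensional signal. The allowed error is $1+\epsilon$ times that of the best $k$-sparse approximation, plus $\delta$ times the norm of the transform. For constant $\epsilon$, on a word RAM, we obtain:

- time $k\log n\,(\log\log n)^{O(1)}$ for every $k$ when $\delta\ge 1/\mathrm{polylog}(n)$, and also whenever $\log k\cdot\log(1/\delta)=O(\log n)$;
- time $O(k\log^{2-c}n)$, with an absolute constant $c>0$, for every $k$ and every $\delta\ge1/\mathrm{poly}(n)$.

The best general bound was $O(k\log n\log(n/k))$. Both results come from a reduction to dense transforms of limited precision. The second also uses the recent algorithm for integer multiplication below $n\log n$.

We also prove that $\Omega(k\log(n/k))$ samples are necessary even for adaptive algorithms, removing a $\log\log n$ factor from the known bound. The first running time is therefore optimal up to $(\log\log n)^{O(1)}$ for $k\le n^{1-\Omega(1)}$.

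## 1 Introduction

When a few coefficients carry most of the energy of a discrete Fourier transform (DFT), they can be found without reading the whole signal. Given access to $x\in\mathbb C^n$, a sparse Fourier algorithm must output, with probability $2/3$, an $O(k)$-sparse vector $\hat z$ with the $\ell_2/\ell_2$ guarantee

$$\|\hat x-\hat z\|_2\le(1+\epsilon)\min_{k\text{-sparse }y}\|\hat x-y\|_2+\delta\|\hat x\|_2 .\tag{1}$$

The last term can be absorbed into the first when the signal-to-noise ratio, namely $\|\hat x\|_2$ divided by the minimum, is at most $\epsilon/\delta$.

Improving on work such as [GMS05], Hassanieh, Indyk, Katabi and Price [HIKP12] achieved (1) in time $O(\frac k\epsilon\log(n/k)\log(n/\delta))$ for $n$ a power of two. They asked whether time $O(k\log n)$ is possible.

Later progress has concerned the number of samples and the dimension. Indyk, Kapralov and Price [IKP14] use $k\log n(\log\log n)^{O(1)}$ samples and $k\log^2n(\log\log n)^{O(1)}$ time. The algorithms of [IK14, Kap17] use $O(k\log n)$ samples but are slower. See [CL26] for higher dimensions and a recent comparison. To our knowledge, two gaps have remained since 2012:

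1. For polynomial sparsity, say $k=\sqrt n$, no algorithm runs in time $o(k\log^2n)$.
2. The lower bound for adaptive sampling is only $\Omega(k\log(n/k)/\log\log n)$ [HIKP12].

**Results.** Throughout, $\tilde O$ hides a fixed power of $\log((\log n)/\epsilon)$. For constant $\epsilon$ this is $(\log\log n)^{O(1)}$. The machine has words of $O(\log n)$ bits, and $n$ need not be a power of two.

**Theorem 1.1.** *There is an absolute constant $\eta>0$ with the following property. Let $k\le n/2$, $0<\epsilon\le1$ and $n^{-O(1)}\le\delta\le1/2$. A non-adaptive algorithm achieves (1) with probability at least $2/3$, using $\tilde O(\frac k\epsilon\log n)$ samples and expected time*

$$\tilde O\Big(\frac k\epsilon\big(\log n+\psi\log(n/k)\big)\Big),\qquad \psi=\min\Big\{\frac{\log k\,\log(1/\delta)}{\log n},\ \log^{1-\eta}n\Big\}.$$

The first term in $\psi$ needs only classical tools. The second uses the multiplication theorem of the preprint [OAI26a], and the resulting $\eta$ is tiny. For constant $\epsilon$, Theorem 1.1 improves on [HIKP12] for all these $\delta$ once $\log(n/k)$ exceeds a fixed power of $\log\log n$. For the remaining $k$, their bound is already $\tilde O(k\log n)$.

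**Theorem 1.2.** *Let $k\le n/8$ and $C\ge1$. Any adaptive algorithm that, with probability $2/3$, achieves (1) with the factor $1+\epsilon$ replaced by $C$ and with $\delta=1/4$ needs $\Omega(k\log(n/k)/\log(2C))$ samples.*

The question of [HIKP12] is thus answered up to $(\log\log n)^{O(1)}$ for polylogarithmic signal-to-noise ratio. We do not answer it in full. When both $k$ and $1/\delta$ are polynomial in $n$, we only lower the exponent of the logarithm below 2.

**Techniques – overview.** As in [GMS05, HIKP12], we permute the spectrum, filter it into bins, and locate isolated frequencies from phase differences. A faster dense DFT would not speed up the algorithm of [HIKP12], whose sample bound equals its time bound.

We therefore follow the outline of [IKP14], the closest earlier work. Each level of the algorithm takes the square root of the current signal-to-noise ratio. It subtracts known coefficients in the time domain, and treats the few coefficients on which it fails separately. We show that all of this can be done in time $\tilde O(k\log n)$, apart from dense DFTs of total length $\tilde O(k\log(n/k))$. Those DFTs need only $O(\log(1/\delta)+\log\log n)$ bits of precision, so many of their entries can share a machine word.

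**New techniques – limited precision.** The rounding error of a coarse DFT is small in total, but it may concentrate in the bins that matter. Making it small in every bin by this bound would cost $\Theta(\log k)$ more bits. We instead let a few bins be corrupt, and arrange that each of them harms at most two frequencies. These frequencies are repaired at full precision, with so few bins that the ordinary FFT is cheap. The relative number of unrepaired frequencies is squared in each step, so $O(\log\log n)$ steps suffice. A rapidly decreasing sparsity schedule also appears in [IPW11].

**New techniques – updating the signal.** Gaussian gridding [DR93] evaluates a sparse signal by spreading each coefficient over up to $\Theta(\log n)$ grid points. Over all hashings this alone would cost $k\log^2n$. By the factorization of Greengard and Lee [GL04], spreading within a short block is a computation of power sums. Fast polynomial arithmetic then reduces its cost to $\tilde O(1)$ per coefficient and grid point.

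**Organization of the paper.** Section 2 fixes notation and states two tools. Section 3 gives the reduction, and Section 4 implements the dense transforms. Section 5 proves the lower bound. Section 6 constructs the two tools, and Section 7 lists open questions.

## 2 Preliminaries

**Notation.** Logarithms are binary, and norms are Euclidean. Let $e(u)=\exp(2\pi\mathbf iu)$, and let $\langle u\rangle$ be the distance from $u$ to the nearest integer. Since (1) is invariant under scaling, we normalize the transform by

$$x_t=\sum_{f\in\mathbb Z_n}\hat x_f\,e(ft/n).$$

Write $\mathrm{Err}(v,s)$ for the distance from $v$ to the nearest $s$-sparse vector. Medians of complex numbers are taken separately in the real and imaginary parts. Put

$$m=\lceil(\log n)/\epsilon\rceil,\qquad\lambda=\lceil\log m\rceil,$$

so that $\tilde O$ hides $\lambda^{O(1)}$. For uniform $a\in\mathbb Z_n$ and fixed vectors $V_f$, orthogonality gives

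$$\mathbb E_a\Big\|\sum_fe(fa/n)V_f\Big\|^2=\sum_f\|V_f\|^2.\tag{2}$$

**Assumptions.** We use a word RAM with multiplication and words of $\Theta(\log n)$ bits. The input is nonzero and in fixed point. After scaling, its entries are Gaussian integers of modulus at most a known $X=n^{O(1)}$. Hence $\|\hat x\|\ge n^{-1/2}$ and $|\hat x_f|\le X$.

If $n$ is bounded or $k/\epsilon\ge n$, the FFT proves Theorem 1.1. So assume that $n$ is large and $\epsilon>k/n$.

A quantity is *negligible* if it can be made at most $n^{-c}$ for any desired constant $c$, chosen after all other constants. Unless stated otherwise, we compute with $O(\log n)$ bits and negligible rounding error. Elementary functions then take $\tilde O(1)$ time [Bre76].

**Definitions.** Let $F$ be the matrix $(e(\pm jt/N))_{j,t}$, where $N$ is a power of two. A *$q$-bit DFT of length $N$* takes $y$ and returns $Fy$ with error at most $2^{-q}\|Fy\|$ plus a negligible term.

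For a unit $\sigma$ of $\mathbb Z_n$, put $\theta_f=\sigma f/n\bmod1$. Fix $\rho=O(\log\log n)$ with $\rho\ge n/\varphi(n)$, using the classical bound for Euler's function.

**Claim 2.1.** *If $f\ne f'$ and $\sigma$ is a uniform unit, then $\Pr[\langle\theta_f-\theta_{f'}\rangle\le\gamma]\le2\rho\gamma$.*

*Proof.* Let $d\ge2$ be the additive order of $f-f'$. The difference $\theta_f-\theta_{f'}$ is uniform on the $\varphi(d)$ reduced fractions with denominator $d$. At most $2\gamma d$ of them lie within $\gamma$ of an integer. Finally, $d/\varphi(d)\le n/\varphi(n)$ because $d\mid n$. ∎

The next two lemmas are proved in Section 6. The first is a mean-square version of the flat window of [HIKP12].

**Lemma 2.2.** *Let $B\ge4$ be a power of two, let $p\ge1$, and let $M$ be the least power of two with $M\ge4Bp$. There are weights $G_t$, $|t|<M/2$, and a function $g:\mathbb R/\mathbb Z\to[0,1]$ such that:*

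- *$|G_t|\le2/B$, and each $G_t$ is computable in $\tilde O(1)$ time;*
- *$g(\theta)=1$ if $\langle\theta\rangle\le\frac1{2B}$, and $g(\theta)=0$ if $\langle\theta\rangle\ge\frac3{2B}$;*
- *with $\hat G(\theta)=\sum_tG_te(\theta t)$, we have $\sum_{j\in\mathbb Z_B}|(\hat G-g)(\theta-j/B)|^2=O(4^{-p})$ for every $\theta$.*

**Lemma 2.3.** *Let $\hat z$ have $O(k)$ nonzero entries, each of modulus $n^{O(1)}$. Let $M\le n^{O(1)}$ be a power of two, and let $q=O(\log n)$ be a positive integer. Given $\sigma$ and $a$, one can compute numbers $\tilde z_t$ such that*

$$\mathbb E_a\sum_{|t|<M/2}|\tilde z_t-z_{a+\sigma t}|^2\le O(4^{-q}M\|\hat z\|^2)+\text{negligible}.$$

*This takes $\tilde O(k+M)$ time and at most one $2q$-bit DFT of length $2M$.*

## 3 Algorithm for the general case

### 3.1 Intuition

We maintain an estimate $\hat z$ with residual $r=\hat x-\hat z$. The target error is $\mu$, where

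$$\mu^2=\mathrm{Err}^2(\hat x,k)+\delta^2\|\hat x\|^2 .$$

The algorithm does not need to know $\mu$.

Suppose that $\|r\|$ is about $2^{2b}\mu$. A window of length about $kb$ then makes the leakage between bins harmless. A coefficient larger than $2^b\mu/\sqrt k$ reveals $b$ bits of its position per phase measurement, so about $\log(n/k)/b$ measurements locate it. The total number of samples, about $k\log(n/k)$, does not depend on $b$.

The procedure Reduce finds all but a $1/\mathrm{poly}(m)$ fraction of these coefficients, and RemoveOutliers deals with the rest. The residual is then about $2^b\mu$, and we halve $b$.

### 3.2 Formal definitions

The procedures take integer parameters $1\le s\le B_0$, $\ 1\le b=O(\log n)$, $\ 1\le p\le q=O(\log n)$, and an odd $T$. From them we derive:

- $B$, the least power of two with $B\ge400\rho B_0$, and $M,G,g$ from Lemma 2.2;
- the bin $h(f)=\mathrm{round}(B\theta_f)\bmod B$;
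- the offsets $\beta_d=2^{b(d-1)}B/2$, and the least $D\ge1$ with $\beta_D\ge n$;
- an odd $R=\Theta(\lambda)$, with a sufficiently large constant.

**HashToBins$(\sigma,a)$**

1. Compute $\tilde z_t$ by Lemma 2.3. If $\hat z=0$, just set $\tilde z_t=0$.
2. For $i\in\mathbb Z_B$, set $y_i=\sum_{t\equiv i\ (B)}G_t(x_{a+\sigma t}-\tilde z_t)$.
3. Return $\tilde U_j(a)\approx\sum_iy_ie(-ij/B)$, computed by a $q$-bit DFT.

**OneRound**

1. Choose a unit $\sigma$ and shifts $a_0,a_{d,i}\in\mathbb Z_n$ ($d\le D$, $i\le R$), uniformly and independently.
2. Call HashToBins with the shifts $a_0$, $a_{d,i}$ and $a_{d,i}+\sigma\beta_d$. Set $v=0$.
3. For each bin $j$, set $\alpha_0=j/B$ and do the following.
   - For $d=1,\dots,D$, let $2\pi c_d$ be the phase of $\operatorname{median}_i\ \tilde U_j(a_{d,i}+\sigma\beta_d)/\tilde U_j(a_{d,i})$. Let $\alpha_d\in\mathbb R/\mathbb Z$ be the solution of $\beta_d\alpha\equiv c_d\pmod 1$ nearest to $\alpha_{d-1}$. Undefined quotients and phases count as zero.
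   - Let $f=\sigma^{-1}\mathrm{round}(n\alpha_D)\bmod n$. If $h(f)=j$, set $v_f=\tilde U_j(a_0)e(-fa_0/n)$.
4. Return $v$.

**Reduce$(s,B_0,b,p,q,T)$**

1. Run OneRound independently $T$ times. Let $u$ be the coordinatewise median of the results.
2. Let $J$ index the $\min(4s,n)$ largest entries of $u$, and add $u_J$ to $\hat z$.
3. Clip the real and imaginary parts of $\hat z$ to $[-X,X]$.

Vectors are stored as lists of their nonzero entries, and $\hat z$ will always be $O(k)$-sparse. Clipping increases no $|r_f|$, and it keeps $\|r\|$ and $\|\hat z\|$ below $n^{O(1)}$.

### 3.3 Properties of HashToBins

Define the ideal bin values

$$U_j(a)=\sum_fr_f\,g(\theta_f-j/B)\,e(fa/n).$$

**Lemma 3.1.** *For every $\sigma$,*

$$\mathbb E_a\|\tilde U(a)-U(a)\|^2\le\Xi:=O\big(4^{-p}\|r\|^2+p^24^{-q}\|\hat z\|^2\big)+\text{negligible}.$$

*A call reads $O(Bp)$ samples. It takes $\tilde O(k+Bp)$ time, plus $O(q)$-bit DFTs of total length $O(Bp)$. If $\hat z=0$, that length is only $B$.*

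*Proof.* With exact subtraction and an exact DFT, the output would be $\sum_fr_f\hat G(\theta_f-j/B)e(fa/n)$. By (2) and Lemma 2.2, its mean squared distance from $U(a)$ is $O(4^{-p}\|r\|^2)$.

Multiplying by $G$, summing modulo $B$, and applying the DFT have squared operator norms at most $4/B^2$, $M/B$ and $B$. By Lemma 2.3, the error of step 1 therefore contributes $O((M/B)^24^{-q}\|\hat z\|^2)$, and $M/B\le8p$.

Each frequency enters at most three ideal bins, so $\mathbb E\|U(a)\|^2\le3\|r\|^2$. Hence the inexact DFT in step 3 contributes $4^{-q}\cdot O(\|r\|^2+p^24^{-q}\|\hat z\|^2)$, which is within the bound since $q\ge p$. The costs follow from Lemmas 2.2 and 2.3. ∎

### 3.4 Properties of OneRound

For the analysis, fix any $\nu\ge n^{-O(1)}$ with

$$\nu^2\ge\mathrm{Err}^2(r,s)/B_0,\qquad\text{and put}\quad\tau=100\cdot2^b\nu.\tag{3}$$

A shift $a$ is *accurate* for $f$ if $|U_{h(f)}(a)-r_fe(fa/n)|\le10\nu$. A round is *good* for $f$ if:

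1. the sum of $|r_{f'}|^2$ over $f'\ne f$ with $\langle\theta_{f'}-\theta_f\rangle<2/B$ is at most $\nu^2$;
2. $a_0$ is accurate; and
3. for each $d$, both $a_{d,i}$ and $a_{d,i}+\sigma\beta_d$ are accurate for more than half of the $i$.

**Claim 3.2.** *For each $f\in\mathbb Z_n$, a round is good for $f$ with probability at least $15/16$.*

*Proof.* By Claim 2.1, a given $f'$ enters the sum in condition 1 with probability at most $4\rho/B\le1/(100B_0)$. So one of the $s$ largest coordinates enters with probability at most $1/100$. The other coordinates contribute at most $\nu^2/100$ in expectation. Condition 1 thus fails with probability at most $2/100$.

Fix $\sigma$ satisfying condition 1. In bin $h(f)$, frequency $f$ has weight 1, and every other frequency of nonzero weight occurs in the sum above. By (2) and Markov's inequality, a uniform shift is inaccurate with probability at most $1/100$. Conditions 2 and 3 therefore fail with probability at most $1/100+D\,2^R50^{-R/2}\le2/100$, since $D=O(\log n)$. ∎

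Goodness refers only to ideal values. To account for leakage and rounding, call bin $j$ *corrupt* if $|\tilde U_j(a)-U_j(a)|>\nu$ for some shift used in the round. Call $f$ *spoiled* in the round if $h(f)$ is corrupt and one of the following holds:

- $v_f\ne0$; or
- $|r_f|>\tau$ and the round is good for $f$.

**Lemma 3.3.** *A corrupt bin spoils at most two frequencies. If the round is good for $f$ and $f$ is not spoiled, then $|v_f-r_f|\le\tau$.*

*Proof.* Each bin sets at most one entry of $v$. Two frequencies in the same bin have $\langle\theta_f-\theta_{f'}\rangle\le1/B$. So by condition 1, a bin contains at most one spoiled frequency of the second kind.

For the second assertion, the case $v_f=0$, $|r_f|\le\tau$ is trivial. In every other case the bin $j=h(f)$ is not corrupt. At accurate shifts its computed values are then within $11\nu$ of $r_fe(fa/n)$. If the bin decodes to $f$, this gives $|v_f-r_f|\le12\nu\le\tau$, including rounding. It remains to show that it does decode to $f$ when $|r_f|>\tau$.

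In that case the values at accurate shifts have relative error at most $\xi=0.11\cdot2^{-b}$. For each $d$, a majority of the quotients lie within $2\xi/(1-\xi)\le3\xi$ of $e(\beta_d\theta_f)$. Their median lies within $3\sqrt2\,\xi<2^{-b}/2$ of it, so

$$\langle c_d-\beta_d\theta_f\rangle\le2^{-b}/8.$$

We show by induction that $\langle\alpha_d-\theta_f\rangle\le1/(4\beta_{d+1})$. For $d=0$ this is the definition of $h(f)$. For $d\ge1$, the solutions of $\beta_d\alpha\equiv c_d$ are spaced $1/\beta_d$ apart, and one of them is within $1/(8\beta_{d+1})$ of $\theta_f$. That solution is within $(\frac1{16}+\frac14)/\beta_d<1/(2\beta_d)$ of $\alpha_{d-1}$, so it is the one chosen. The spare factor of two absorbs rounding.

Finally, $\langle\alpha_D-\theta_f\rangle<1/(2n)$, which identifies $f$. ∎

### 3.5 Properties of Reduce

Let $Q=T(1+2RD)$ be the number of calls to HashToBins, and let $C_0=240000$.

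**Lemma 3.4.** *Assume (3), and let $r'$ be the residual after Reduce. There is a random set $W$ with*

$$\mathbb E|W|\le17\,TB\,2^{-T}+2Q\,\Xi/\nu^2\tag{4}$$

*such that, whenever $|W|\le s'\le s$,*

$$\mathrm{Err}^2(r',s')\le\mathrm{Err}^2(r,s)+C_0\,s\,4^b\nu^2.\tag{5}$$

*Outside HashToBins, the expected time is $\tilde O(QB+TB\log n)$.*

*Proof.* Let $W_1$ consist of the frequencies spoiled in some round. By Lemma 3.1, the expected number of corrupt bins over all rounds is at most $Q\Xi/\nu^2$. Lemma 3.3 gives $\mathbb E|W_1|\le2Q\Xi/\nu^2$.

Call $f$ *relevant* if $|r_f|>\tau$, or if $v_f\ne0$ in some round. Let $W_2$ consist of the relevant $f$ for which at least $T/2$ rounds are not good.

By (3), at most $s+B_0\le B$ frequencies have $|r_f|>\tau$. Each is in $W_2$ with probability at most $2^T16^{-T/2}=2^{-T}$. Next condition on any one round, which has at most $B$ nonzero entries. Such an entry is in $W_2$ only if at least $T/2-1$ of the other, independent rounds are not good for it. This has probability at most $16\cdot2^{-T}$. Hence $\mathbb E|W_2|\le(16T+1)B2^{-T}$, and $W=W_1\cup W_2$ satisfies (4).

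Every $f\notin W$ satisfies $|u_f-r_f|\le\tau':=\sqrt2\,\tau$. For relevant $f$ this follows from Lemma 3.3, applied to a majority of the rounds. For other $f$ we have $u_f=0$ and $|r_f|\le\tau$.

We pass to an $\ell_2$ bound as in the analysis of Count-Sketch [PW11]. If $4s\ge n$, then (5) is immediate. Otherwise, let $H$ index the $s$ largest entries of $r$, and set

$$A=H\setminus(J\cup W),\qquad A'=J\setminus(H\cup W).$$

Then $|A'|\ge2s$. Let $\gamma=\max_{f\in A}|r_f|$, or $0$ if $A$ is empty. By the choice of $J$, every $f\in A'$ has $|r_f|\ge\gamma-2\tau'$. Therefore

$$\|r_A\|^2\le s\gamma^2\le2s(\gamma-2\tau')_+^2+8s\tau'^2\le\|r_{A'}\|^2+8s\tau'^2 .$$

It follows that

$$\|(r-u_J)_{W^c}\|^2\le4s\tau'^2+\|r_A\|^2+\|r_{(H\cup J\cup W)^c}\|^2\le12s\tau'^2+\|r_{H^c}\|^2,$$

which gives (5).

Decoding takes $\tilde O(QB)$ time. Drawing and inverting each $\sigma$ takes $\tilde O(\log n)$ expected time. Merging the $T$ lists and selecting $J$ takes $O(TB\log n)$ time by sorting. ∎

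### 3.6 Properties of RemoveOutliers

Put $k_1=\lceil k/m^2\rceil$, $\ \Delta_i=m^{8\cdot2^i}$ and $s_i=\lfloor k_1/\Delta_i\rfloor$.

**RemoveOutliers.** For $i=0,1,\dots$, as long as $s_i\ge1$, run Reduce with

$$s=s_i,\quad B_0=k_1,\quad b=\lfloor\tfrac14\log\Delta_i\rfloor,\quad p=q=\Theta(\log n),\quad T=\Theta(\log\Delta_i).$$

The constants are sufficiently large. All DFTs are done by the ordinary FFT at full precision.

**Lemma 3.5.** *With probability $1-O(m^{-8})$, RemoveOutliers turns the residual $r$ into a residual $r'$ with*

$$\|r'\|^2\le(1+\epsilon)\big(\mathrm{Err}^2(r,s_0)+\delta^2\|\hat x\|^2\big).$$

*It adds at most $k$ nonzero entries to $\hat z$. It uses $\tilde O(k\log n)$ samples and expected time, including its DFTs.*

*Proof.* There is nothing to prove if $s_0=0$. Otherwise, let $r^{(i)}$ be the residual before step $i$, and put

$$\Phi_i=\mathrm{Err}^2(r^{(i)},s_i)+\delta^2\|\hat x\|^2.$$

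Apply Lemma 3.4 with $\nu^2=\Phi_i/k_1$. Since $B=O(\lambda k_1)$, the choice of $T$ makes the first term of (4) at most $k_1/(2\Delta_i^3)$. This quantity is at least $1/(2n^2)$, because $\Delta_i\le k_1\le n$. The choice of $p$ and $q$ makes the second term smaller than $1/(2n^2)$.

By Markov's inequality, $|W|\le\lfloor k_1/\Delta_i^2\rfloor=s_{i+1}$ except with probability $1/\Delta_i$. In that case (5) gives

$$\Phi_{i+1}\le(1+C_0\Delta_i^{-1/2})\,\Phi_i .$$

The product of these factors is $1+O(m^{-4})\le1+\epsilon$. The loop ends with $s_i=0$, which proves the error bound. The support grows by at most $4\sum_is_i\le k$.

There are $O(\lambda)$ steps. In each, $T=O(b)$ and $D=O((\log n)/b)$, so $Q=\tilde O(\log n)$. Since $s_0\ge1$, we have $k_1\le2k/m^2$. Hence $Bp=\tilde O(k/\log n)$, and a call to HashToBins takes $\tilde O(k)$ time even with the ordinary FFT. ∎

### 3.7 Properties of SparseFFT

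Let $P=\lceil\log(1/\delta)\rceil$ and $L=\lceil\log(2n/k)\rceil$. Let $b^*$ be the least power of two with $b^*\ge\min(P,L)$.

**SparseFFT.** Set $\hat z=0$. For $b=b^*,b^*/2,\dots,1$:

1. Let $\ell=P$ if $b=b^*$, and $\ell=2b+3$ otherwise.
2. Run Reduce with $s=2k$, $\ B_0=\lceil2C_0k/\epsilon\rceil$, this $b$, $\ p=\ell+10\lambda$, $\ q=p+P$ and $T=20\lambda+1$.
3. Run RemoveOutliers.
4. If $b>1$, keep only the $k$ largest entries of $\hat z$.

**Theorem 3.6.** *With probability $1-O(\lambda/m)$, SparseFFT ends with a $10k$-sparse $\hat z$ such that $\|\hat x-\hat z\|^2\le(1+9\epsilon)\mu^2$. It is non-adaptive. It uses $\tilde O(\frac k\epsilon\log n)$ samples and expected time, plus calls to $O(P+\lambda)$-bit DFTs. Each of these has length at most $km^{O(1)}$, and their total length is $\tilde O(\frac k\epsilon L)$.*

*Proof.* We show that every level starts with $\hat z$ being $k$-sparse and $\|r\|\le2^\ell\mu$. This holds initially because $\|\hat x\|\le\mu/\delta$.

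Consider one level, and take $\nu^2=\mu^2/B_0$. Condition (3) holds since $\mathrm{Err}(r,2k)\le\mathrm{Err}(\hat x,k)$. Also $\|\hat z\|\le(2^P+2^\ell)\mu$ and $p=O(m)$, so Lemma 3.1 gives

$$\Xi=O(p^24^{-10\lambda}\mu^2)=O(m^{-18}\mu^2).$$

We have $Q=O(m^2)$, $B_0=O(km)$ and $TB=O(km^2)$. Thus (4) gives $\mathbb E|W|=O(km^{-15})\le k_1/m^9$. So $|W|\le s_0$ except with probability $1/m$. By (5), the residual after step 2 then satisfies

$$\mathrm{Err}^2(r,s_0)\le\mathrm{Err}^2(\hat x,k)+\epsilon4^b\mu^2 .$$

By Lemma 3.5, the residual after step 3 satisfies

$$\|r\|^2\le(1+\epsilon)(1+\epsilon4^b)\mu^2 .$$

For $b=1$ this is at most $(1+9\epsilon)\mu^2$, and $\hat z$ has at most $k+8k+k$ nonzero entries.

For $b>1$ it gives $\|r\|\le2^{b+1}\mu$. Step 4 moves $\hat z$ by $\mathrm{Err}(\hat z,k)\le\|r\|+\mu$, so the new residual has norm at most $2^{b+3}\mu$. This is the invariant for the level $b/2$. A union bound over the $O(\lambda)$ levels proves correctness.

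We now bound the cost of step 2. Since $B\ge k$ and $b\le2L$, we have $D=O(L/b)$ and $Q=\tilde O(L/b)$. Also $B=\tilde O(k/\epsilon)$.

- At the first level, $p=\tilde O(P)$. The samples and time are $\tilde O(\frac k\epsilon PL/b^*)=\tilde O(\frac k\epsilon\max(P,L))$. Since $\hat z=0$, the DFTs have total length only $QB=\tilde O(\frac k\epsilon L)$.
- At later levels, $p=\tilde O(b)$. The calls to HashToBins have samples, time and total DFT length $\tilde O(QBp)=\tilde O(\frac k\epsilon L)$.

The remaining work is $\tilde O(\frac k\epsilon\log n)$ by Lemmas 3.4 and 3.5. At every level $\ell=O(P)$, so $q=O(P+\lambda)$. Each DFT has length $O(Bp)\le km^{O(1)}$. The sample positions depend only on the parameters and the random choices. ∎

Running SparseFFT with $\epsilon/5$ and $\delta/2$ gives (1).

## 4 Dense transforms at limited precision

Let $N\le n^{O(1)}$ and $q=O(\log n)$. Packing several transform entries into one word is familiar over small finite fields [Ind98, CJVX23]. Over $\mathbb C$ we combine it with block floating point.

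**Lemma 4.1.** *With words of $w=\Omega(\log n)$ bits, a $q$-bit DFT of length $N$ takes time $\tilde O\big(N(1+q\log N/w)\big)$.*

*Proof.* Normalize all steps to be unitary. Write $N=N_1N_2$ with $N_1,N_2\ge\sqrt{N/2}$. The Cooley–Tukey factorization consists of $N_2$ transforms of length $N_1$, a diagonal multiplication, and $N_1$ transforms of length $N_2$. We do the diagonal multiplication at full precision.

Let $q'=q+C\lambda$ for a large constant $C$, and let $K=\min(\lceil w/q'\rceil,\log N)$. Within each batch, run the radix-2 FFT on $K$ transforms at once, padding the last group with zeros. Store the $K$ values at one position as a common power of two times $K$ Gaussian integers. The largest real or imaginary part has $q'$ bits, unless all are zero. With fields of $O(q')$ bits, this record occupies $O(1)$ words.

A butterfly $(A,A')\mapsto(A\pm\omega A')/\sqrt2$ uses the same $\omega$ in all $K$ transforms. Round its coefficients to $q'$ bits. It can then be applied to two records by $O(1)$ shifts, masks, additions and multiplications of whole words, with a fixed bias in each field to handle signs. The new exponents are found by binary search, using $O(\lambda)$ word-parallel comparisons.

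Each entry incurs an error of $O(2^{-q'})$ times the largest entry of $A$ and $A'$. So each butterfly, and hence each layer, has relative $\ell_2$ error $O(\sqrt K2^{-q'})$. The $\log N$ exact layers are unitary, so the total relative error is $O(\sqrt K2^{-q'}\log N)\le2^{-q}$.

Packing and unpacking take $\tilde O(N)$ time, and the butterflies take $\tilde O(N\log N/K)$. ∎

For high precision we use the following result.

**Theorem 4.2 ([OAI26a]).** *A fixed deterministic Turing machine, with a finite alphabet and finitely many one-dimensional tapes, multiplies two $t$-bit integers in $O(t\log^{1-\kappa}t)$ steps, where $\kappa=2^{-182}$.*

**Lemma 4.3.** *A DFT of length $N$ can be computed with negligible error in time $\tilde O(N\log^{1-\eta}n)$, where $\eta=\kappa/(1+\kappa)$.*

*Proof.* If $\log N\le\log^{1-\eta}n$, use the ordinary FFT. Otherwise, the identity $2jt=j^2+t^2-(j-t)^2$ turns the DFT into two diagonal multiplications and one convolution of length $O(N)$ [Blu70].

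Round both sequences to $O(\log n)$ bits. Split them into real and imaginary parts, and these into positive and negative parts. Write each part as one integer, with $O(\log n)$ bits per entry and enough padding to prevent carries between entries. The convolution is then read off from $O(1)$ products of $O(N\log n)$-bit integers. By Theorem 4.2, these take $\tilde O(N\log n\log^{1-\kappa}N)$ Turing machine steps.

We simulate $\Theta(\log N)$ steps per RAM operation, as in [HPV75]. Store each tape in blocks of $\lceil c\log N\rceil$ cells. That many steps depend only on the state, the head offsets, and the three blocks around each head. For a small constant $c$, the outcomes of all such configurations can be tabulated in $O(N)$ time. Writing the input and reading the output take $O(N\log n/\log N)$ time.

The total is $\tilde O(N\log n/\log^\kappa N)$. This is within the stated bound because $\kappa(1-\eta)=\eta$. ∎

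*Proof of Theorem 1.1.* The DFTs in Theorem 3.6 have $q=O(\log(1/\delta)+\lambda)$ and $\log N\le\log k+O(\lambda)$. The better of Lemmas 4.1 and 4.3 computes each in time $\tilde O(N(1+\psi))$. Their total length is $\tilde O(\frac k\epsilon\log(n/k))$. ∎

Theorem 3.6 accepts any DFT routine. With words of $\log^2n$ bits, Lemma 4.1 gives time $\tilde O(\frac k\epsilon\log n)$ for all $k$ and $\delta$ in Theorem 1.1. With exact complex arithmetic and supplied roots of unity, a DFT takes $O(N\log^{0.997}N)$ operations by [YL26], which builds on [OAI26b]. If its outputs can be rounded at unit cost, one may take $\psi=\log^{0.997}k$ in that model.

## 5 Lower bound

We use the family of supports from [PW11, HIKP12]. The argument in [HIKP12] loses a factor $\log\log n$ because an adaptive algorithm might aim at the peaks of the signal. These peaks carry little energy, so we delete them and count the change as noise.

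*Proof of Theorem 1.2.* Take $k$ disjoint blocks of $d=\lfloor n/k\rfloor\ge8$ frequencies, and consider supports with one element in each block. At most $2^kd^{k/2}$ supports differ from a given one in fewer than $k/2$ blocks. A greedy choice therefore gives a family $\mathcal F$ of at least $(d/4)^{k/2}$ supports whose pairwise symmetric differences have size at least $k$.

For $S\in\mathcal F$, let $\hat y$ have random signs on $S$ and vanish elsewhere. Expanding the fourth power gives $\mathbb E|y_t|^4\le3k^2$ for every $t$. Fix signs with $\frac1n\sum_t|y_t|^4\le3k^2$, and call the result $y^S$. Distinct vectors $\hat y^S$ are at distance at least $\sqrt k$.

Let $A=20(C+1)$. Set $x^S_t=0$ if $|y^S_t|>A\sqrt k$. Otherwise, let $x^S_t$ be the point of $\frac{\sqrt k}A\mathbb Z[\mathbf i]$ nearest to $y^S_t$. By Parseval's identity,

$$\|\hat x^S-\hat y^S\|^2=\frac1n\sum_t|x^S_t-y^S_t|^2\le\frac{3k^2}{A^2k}+\frac k{2A^2}\le\frac{4k}{A^2}.$$

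Hence $\mathrm{Err}(\hat x^S,k)\le2\sqrt k/A$ and $\|\hat x^S\|\le1.05\sqrt k$. A correct output on $x^S$ satisfies

$$\|\hat z-\hat y^S\|\le(C+1)\frac{2\sqrt k}A+\frac{1.05\sqrt k}4<\frac{\sqrt k}2,$$

and so it determines $S$.

All the signals $x^S$ take values in one alphabet $\Sigma$ of size $O(A^4)$. Fix the random choices of the algorithm so that it succeeds on at least two thirds of them. If it reads at most $N$ samples, it is now a decision tree with at most $|\Sigma|^N$ leaves. Therefore $|\Sigma|^N\ge\frac23(d/4)^{k/2}$, and $N=\Omega(k\log(n/k)/\log(2C))$. ∎

For constant $C$, these signals are, after scaling, vectors of bounded Gaussian integers. They therefore meet the assumptions of Section 2. The proof works for any constant success probability, so by Markov's inequality it also bounds the expected number of samples.

## 6 Efficient constructions of windows and sparse evaluations

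*Proof of Lemma 2.2.* Let $S=2B\sqrt p$ and

$$G(t)=\frac{\sin(2\pi t/B)}{\pi t}\exp(-\pi t^2/S^2),\qquad G(0)=2/B.$$

Take $G_t=G(t)$ for $|t|<M/2$. The continuous Fourier transform $\Gamma$ of $G$ is the indicator of $[-1/B,1/B]$ convolved with the probability density $S\exp(-\pi S^2\theta^2)$. This density has mass at most $\exp(-\pi S^2u^2)$ outside $[-u,u]$. Thus $0\le\Gamma\le1$, and

$$1-\Gamma(\theta)\le e^{-\pi p}\ \text{ if }|\theta|\le\tfrac1{2B},\qquad\Gamma(\theta)\le e^{-4\pi p(B|\theta|-1)^2}\ \text{ if }|\theta|\ge\tfrac3{2B}.$$

Let $\Gamma_0$ equal 1 in the first range, 0 in the second, and $\Gamma$ in between. Let $g$ be its periodization, which has the stated shape because $B\ge4$. The sum of $|\Gamma-\Gamma_0|$ along any progression of step $1/B$ is $O(e^{-\pi p})$. By Poisson summation, $\sum_{t\in\mathbb Z}G(t)e(\theta t)$ is the periodization of $\Gamma$. So the third property holds for the untruncated sequence.

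For $i\ge0$ and $|t|\ge M/2+iB$ we have $|G(t)|\le\frac2Be^{-\pi(p+i)}$. The omitted terms in each residue class modulo $B$ therefore have total modulus $O(e^{-\pi p}/B)$. By Parseval's identity in $\mathbb Z_B$, truncation changes the vector of values at $\theta-j/B$ by $O(e^{-\pi p})$ in norm. ∎

The next claim is the standard transposed Vandermonde product [CKL89], together with a bound on its precision.

**Claim 6.1.** *Let $\ell=O(\log n)$. Given $s$ pairs $(A_i,\zeta_i)$ with $|A_i|\le n^{O(1)}$ and $|\zeta_i|=O(1)$, all sums $\sum_iA_i\zeta_i^t$ with $0\le t<\ell$ can be computed with negligible error in time $\tilde O(s+\ell)$.*

*Proof.* By splitting the pairs into groups, we may assume $s\le\ell$. The sums are the first $\ell$ coefficients of the power series $\sum_iA_i/(1-\zeta_iY)$. Add the fractions along a balanced tree, invert the denominator modulo $Y^\ell$ by Newton iteration, and multiply by the numerator. This takes $O(\lambda)$ stages of polynomial products, each of total degree $O(\ell)$. With the FFT it takes $\tilde O(\ell)$ operations.

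All exact intermediate coefficients are at most $2^{O(\ell)}n^{O(1)}=n^{O(1)}$. In particular, the $t$-th coefficient of the inverse is at most $\binom{\ell+t}t\max_i|\zeta_i|^t$. So each stage magnifies earlier errors by at most $n^{O(1)}$. Arithmetic with $O(\lambda\log n)$ bits therefore suffices, and it costs $\tilde O(1)$ per operation. The sums are $n^{O(1)}$-Lipschitz in the inputs, so negligible input errors remain negligible. ∎

*Proof of Lemma 2.3.* Put $A_f=\hat z_fe(fa/n)$, so that $z_{a+\sigma t}=\sum_fA_fe(\theta_ft)$. If $M\le q$, apply Claim 6.1 directly after shifting the range of $t$. Assume now that $M>q$.

Let $\gamma(u)=q^{-1/2}\exp(-\pi u^2/q)$, whose transform is $\hat\gamma(\xi)=\exp(-\pi q\xi^2)$. Put $u_f=2M\theta_f\in[0,2M)$. If $u_f\in[iq,(i+1)q)$, assign $f$ to block $i$, and let $J_f$ be the set of integers in $[(i-1)q,(i+2)q)$. Define $y\in\mathbb C^{2M}$ by adding $A_f\gamma(j-u_f)$ to position $j\bmod2M$, for every $f$ and every $j\in J_f$. Using a $2q$-bit DFT, output

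$$\tilde z_t\approx\hat\gamma(\xi)^{-1}\sum_jy_je(j\xi),\qquad\xi=\frac t{2M}\in[-\tfrac14,\tfrac14].$$

*Error.* Poisson summation gives

$$\sum_{j\in\mathbb Z}\gamma(j-u_f)e(j\xi)=\sum_{l\in\mathbb Z}\hat\gamma(\xi-l)\,e(u_f(\xi-l)).$$

Divide by $\hat\gamma(\xi)\ge e^{-\pi q/16}$. The term $l=0$ becomes $e(\theta_ft)$. The other terms total $O(e^{-\pi q/2})$, since $(\xi-l)^2-\xi^2\ge|l|/2$. Every $j\notin J_f$ has $|j-u_f|\ge q$, so the omitted terms on the left contribute $O(e^{-\pi q+\pi q/16})$.

Each exponential $e(\theta_ft)$ is thus reproduced with an error $O(2^{-q})$ that does not depend on $a$. By (2), an exact DFT would give total mean squared error $O(4^{-q}M\|\hat z\|^2)$.

Since $\sum_j\gamma(j-u)\le2$, equation (2) also gives $\mathbb E\|Fy\|^2=2M\,\mathbb E\|y\|^2\le8M\|\hat z\|^2$. The inexact DFT therefore adds $O(16^{-q}e^{\pi q/8}M\|\hat z\|^2)$, which is within the bound.

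*Time.* In block $i$, write $j=(i-1)q+j'$ with $0\le j'<3q$, and put $v_f=u_f-(i-1)q\in[q,2q)$. As in [GL04],

$$\gamma(j-u_f)=\gamma(j')\cdot e^{-\pi v_f^2/q}\cdot\big(e^{2\pi v_f/q}\big)^{j'},\qquad e^{2\pi v_f/q}\le e^{4\pi}.$$

If the block has $k_i$ frequencies, Claim 6.1 computes its contribution to $y$ in time $\tilde O(k_i+q)$. There are $O(M/q)$ blocks, so the total is $\tilde O(k+M)$. ∎

## 7 Open questions

- Is time $\tilde O(k\log n)$ possible with $O(\log n)$-bit words when both $k$ and $1/\delta$ are polynomial in $n$? By Theorem 3.6, a dense DFT in time $\tilde O(N)$ would suffice. A negative answer would therefore imply a superlinear lower bound for the dense DFT.
- Can the $\log\log n$ factors be removed, at least for constant $\epsilon$ and $\delta$?
- Can exactly $k$-sparse spectra be computed in time $o(k\log n)$ for all $k$? Theorem 1.2 does not apply to them.

## References

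[Blu70] L. Bluestein. A linear filtering approach to the computation of discrete Fourier transform. *IEEE Trans. Audio Electroacoust.*, 1970.

[Bre76] R. Brent. Fast multiple-precision evaluation of elementary functions. *J. ACM*, 1976.

[CJVX23] T. Chan, C. Jin, V. Vassilevska Williams, Y. Xu. Faster algorithms for text-to-pattern Hamming distances. arXiv:2310.13174.

[CKL89] J. Canny, E. Kaltofen, Y. Lakshman. Solving systems of non-linear polynomial equations faster. *ISSAC*, 1989.

[CL26] M. Cheraghchi, J. Lyu. A nonadaptive sparse Fourier transform in every dimension. arXiv:2611.25334.

[DR93] A. Dutt, V. Rokhlin. Fast Fourier transforms for nonequispaced data. *SIAM J. Sci. Comput.*, 1993.

[GL04] L. Greengard, J.-Y. Lee. Accelerating the nonuniform fast Fourier transform. *SIAM Review*, 2004.

[GMS05] A. Gilbert, S. Muthukrishnan, M. Strauss. Improved time bounds for near-optimal sparse Fourier representations. *SPIE Wavelets XI*, 2005.

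[HIKP12] H. Hassanieh, P. Indyk, D. Katabi, E. Price. Nearly optimal sparse Fourier transform. *STOC*, 2012. arXiv:1201.2501.

[HPV75] J. Hopcroft, W. Paul, L. Valiant. On time versus space and related problems. *FOCS*, 1975.

[IK14] P. Indyk, M. Kapralov. Sample-optimal Fourier sampling in any constant dimension. *FOCS*, 2014.

[IKP14] P. Indyk, M. Kapralov, E. Price. (Nearly) sample-optimal sparse Fourier transform. *SODA*, 2014.

[Ind98] P. Indyk. Faster algorithms for string matching problems: matching the convolution bound. *FOCS*, 1998.

[IPW11] P. Indyk, E. Price, D. Woodruff. On the power of adaptivity in sparse recovery. *FOCS*, 2011.

[Kap17] M. Kapralov. Sample efficient estimation and recovery in sparse FFT via isolation on average. *FOCS*, 2017.

[OAI26a] OpenAI. Integer multiplication below $n\log n$. Preprint, github.com/openai/math, September 2026.

[OAI26b] OpenAI. An explicit power saving for the exact discrete Fourier transform. Preprint, github.com/openai/math, September 2026.

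[PW11] E. Price, D. Woodruff. $(1+\epsilon)$-approximate sparse recovery. *FOCS*, 2011.

[YL26] Z. Yao, S. Liu. A numerical refinement of an exact discrete Fourier transform bound. arXiv:2611.01257.
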